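\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ff}{\mathcal{F}}
\newcommand{\hf}{\widehat{\mathcal{F}}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\vv}{\mathcal{V}}
\newcommand{\res}{\upharpoonright}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Spreading models and Rosenthal's basis problem]{Unique finite order spreading models and Rosenthal's basis problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A uniformly convex Banach space $X$ with a symmetric basis is constructed which contains no $\ell^p$ and has the following property. For every $k\in\nn$, all non trivial $k$-spreading models and all $k$-iterated spreading models of $X$ generate spaces isomorphic to $X$, and the Schauder basic ones are equivalent to the basis of $X$. This strengthens a theorem of Argyros, Kanellopoulos and Tyros. In addition, every normalized weakly null sequence in $X$ has a subsequence equivalent to the basis. Hence the unique spreading model problem and Rosenthal's basis problem both have a negative answer. The construction covers all orders up to any prescribed countable ordinal, and for spaces of this kind such a bound is shown to be necessary.
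\end{abstract}

\maketitle

\section*{Introduction}
This work starts from a theorem of S. A. Argyros, V. Kanellopoulos and K. Tyros \cite{AKT1}, according to which the spreading models of finite order of a Banach space need not contain a classical sequence space. We show that they need not produce any new space at all, even when the initial space is uniformly convex and contains no $\ell^p$.

Spreading models are due to A. Brunel and L. Sucheston \cite{BS}. In view of Krivine's theorem \cite{Kr} it was natural to expect that every Banach space has some $\ell^p$ or $c_0$ as a spreading model. E. Odell and Th. Schlumprecht \cite{OS} disproved this, and asked whether one of these spaces is always reached after passing to a spreading model finitely many times. To settle that question, the authors of \cite{AKT1} introduced the $k$-spreading models, which are generated by families $(x_s)_{s\in[\nn]^k}$. They found a reflexive space with an unconditional basis such that no space generated by a $k$-spreading model, or by a $k$-iterated spreading model, contains $\ell^p$ or $c_0$ \cite[Section 11]{AKT1}. The hierarchy was continued through the countable ordinals in \cite{AKT2}.

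The space of \cite{AKT1} contains the spaces $\ell^1_n$ uniformly, and its spreading models are not identified there. Two well known problems ask whether an example of this sort must have many spreading models. The \emph{unique spreading model problem} of Argyros asks whether, if all normalized weakly null sequences of a reflexive space have equivalent spreading models, these must be equivalent to the usual basis of $\ell^p$ or $c_0$. \emph{Rosenthal's basis problem} asks the same of a normalized basis which is equivalent to a subsequence of each of its normalized block sequences. Without the passage to a subsequence, this is a theorem of M. Zippin \cite{Z}. We refer to \cite[Problems 3 and 4]{DLT} for both problems. Each has a positive answer when the equivalence constants are uniformly bounded, and under some other additional hypotheses; see \cite{AOST,DOS} for the first and \cite{FPR} for the second.

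Our main result is the following.

\begin{thm}\label{main}
Let $1<p<\infty$ and $\omega\leq\xi<\omega_1$. There is a uniformly convex Banach space $X$ with a normalized $1$-symmetric basis $(e_n)_n$ which has the following properties.
\begin{enumerate}
\item[(i)] $X$ contains no isomorphic copy of $\ell^r$, $1\leq r<\infty$, or $c_0$.
\item[(ii)] Every normalized weakly null sequence in $X$ has a subsequence which is equivalent to $(e_n)_n$ and spans a complemented subspace.
\item[(iii)] Let $(\widetilde e_n)_n$ be a non trivial spreading model of $X$ of order at most $\xi$ (for instance a $k$-spreading model, for any $k\in\nn$), or a $k$-iterated spreading model of $X$. Then $(\widetilde e_n)_n$ is equivalent to $(e_n)_n$ if it is Schauder basic, and to $(e_1+e_{n+1})_n$ otherwise. In both cases it generates a space isomorphic to $X$.
\item[(iv)] $X$ is $p$-concave, and for every $1\leq r<p$ it satisfies an upper $\ell^r$-estimate for disjointly supported vectors.
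\end{enumerate}
\end{thm}

Parts (i) and (iii) contain the theorem of \cite{AKT1} quoted above. They also answer in the negative the unique spreading model problem, and with it the version for countably many spreading models posed by S. J. Dilworth, E. Odell and B. Sari \cite[Problem 1.6]{DOS}. Normalized block sequences in a reflexive space are weakly null, so (i) and (ii) answer Rosenthal's problem in the negative.

The closest earlier examples known to us are of two kinds. Z. Altshuler \cite{A} constructed a space with a symmetric basis, containing no $\ell^p$ or $c_0$, in which all symmetric basic sequences are equivalent; subsymmetric analogues appear in \cite{CDKM,DKSS}. Schlumprecht's space \cite{AS} and its superreflexive variants \cite{CKKM} embed complementably into each of their infinite dimensional subspaces. The first results concern special sequences, and the second allow one to pass to further blocks. In (ii) the sequence is arbitrary and only a subsequence is taken.

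The space in Theorem \ref{main} depends on $\xi$. Our second result shows that no single space satisfies Theorem \ref{main} for all $\xi<\omega_1$.

\begin{thm}\label{sharp}
Let $1<p<\infty$ and let $Y$ have a normalized $1$-subsymmetric basis $(e_n)_n$ which satisfies an upper $\ell^r$-estimate on block sequences for every $1\leq r<p$. Suppose that every Schauder basic spreading model of $Y$, of every countable order, is equivalent to $(e_n)_n$. Then $(e_n)_n$ is dominated by the usual basis of $\ell^p$. If $Y$ is also $p$-concave, the two bases are equivalent.
\end{thm}

Let us describe the construction. The norm is built from finite trees. A node of weight $j$ forms an $\ell^{r_j}$-sum of its children, where $r_j$ increases to $p$, and the weights increase along every branch. By convexity alone, the basis then dominates all normalized disjointly supported sequences. For the reverse estimate we attach trees which norm the given vectors to the leaves of a tree which norms the coefficients. This requires the vectors to be normed by trees with disjoint sets of weights. To obtain such trees, we limit the number of children of a node whose branches can keep using weights from the same ranges. The limit can be raised by one at the cost of halving the number of children, and doing so at all nodes at once changes the norm only by a constant factor.

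Constraints on the weights in a norming tree go back to \cite{OS}, and constraints with increasing weights were used by Argyros and P. Motakis \cite{AM} to obtain spaces with a unique $\ell^p$ spreading model. As in the work of T. Figiel and W. B. Johnson \cite{FJ}, uniform convexity comes from convexity and concavity of the lattice. The treatment of supports in Section \ref{smodels} is a form of the canonical tree decomposition of \cite{AKT1}. The proof of Theorem \ref{sharp} combines the blocking argument of R. C. James \cite{J} with an ordinal index in the manner of J. Bourgain \cite{B}.

\subsection*{Notation}
All spaces are real and $\nn=\{1,2,\ldots\}$. Intervals are intervals of $\nn$. The set of infinite subsets of $M\subseteq\nn$ is $[M]^\infty$, the $i$-th element of $M$ is $M(i)$, and $M(s)=\{M(i):i\in s\}$. We write $s<t$ if each element of $s$ is less than each element of $t$, and $t\sqsubseteq s$ if $t$ is an initial segment of $s$. For a finite nonempty $t$ we put $t^-=t\setminus\{\max t\}$. The power set $2^\nn$ carries the product topology.

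The unit vectors of $c_{00}$ are denoted by $e_n$ and its positive cone by $c_{00}^+$. Powers and products of sequences are taken coordinatewise. The restriction of $x$ to $E\subseteq\nn$ is $E(x)$, and $\|x\|_r=(\sum_n|x(n)|^r)^{1/r}$ for $r>0$. For Banach lattice terminology see \cite{LT}.

\section{Spreading models of countable order}\label{sprel}
This section collects the notions and results of \cite{AKT1,AKT2} that we use.

A family $\mathcal R$ of finite subsets of $\nn$ is \emph{regular} if it is compact, closed under taking subsets, and spreading. The last condition means that $t\in\mathcal R$ whenever $s\in\mathcal R$, $|t|=|s|$ and $s(i)\leq t(i)$ for all $i$. The \emph{order} $o(\mathcal R)$ is the rank of $\emptyset$ in the well founded tree $(\mathcal R,\sqsubseteq)$. A \emph{regular thin} family $\ff$ is the set of $\sqsubseteq$-maximal members of a regular family, denoted by $\hf$, and $o(\ff)=o(\hf)$. Thus $[\nn]^k$ is regular thin of order $k$. If $t\in\hf\setminus\ff$, then $t\cup\{n\}\in\hf$ for all large $n$. We write $\ff\res M=\{s\in\ff:s\subseteq M\}$.

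A finite sequence $(s_i)_{i=1}^l$ of nonempty finite sets is a \emph{plegma family} if $s_i(k)<s_{i'}(k)$ for $i<i'$, and $s_i(k)<s_{i'}(k+1)$ for all $i,i'$, whenever both sides are defined. Its members are pairwise disjoint. A bounded family $(x_s)_{s\in\ff\res M}$ in a Banach space \emph{generates} a sequence $(\widetilde e_n)_n$ of a seminormed space as a \emph{spreading model of order} $o(\ff)$ if, for all $l\in\nn$ and $a_1,\ldots,a_l\in\rr$,
\[
\Big\|\sum_{i=1}^la_i\widetilde e_i\Big\|=\lim\Big\|\sum_{i=1}^la_ix_{s_i}\Big\|,
\]
where $(s_i)_{i=1}^l$ runs over the plegma families in $\ff\res M$ and $\min s_1\to\infty$. (The original definition prescribes a rate of convergence, which can be achieved by thinning $M$.) For $\ff=[\nn]^k$ these are the $k$-spreading models, and $k=1$ is the classical case. The model is \emph{trivial} if $\|\widetilde e_1-\widetilde e_2\|=0$. The $1$-iterated spreading models are the non trivial classical ones, and the $(k+1)$-iterated ones are the $1$-iterated spreading models of the spaces generated by the $k$-iterated ones.

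The following facts are proved in \cite[Sections 2--4]{AKT2}. In them $\ff$ is regular thin and $M\in[\nn]^\infty$.
\begin{enumerate}
\item[(F1)] There are regular thin families of every countable order, and the tree $\hf\res M$ has the same order as $\hf$.
\item[(F2)] If $\g$ is regular and $o(\ff)\leq o(\g)$, there is $H\in[\nn]^\infty$ with $H(t)\in\g$ for all $t\in\hf$.
\item[(F3)] There is $M'\in[M]^\infty$ such that every infinite subset of $M'$ has an initial segment in $\ff$.
\item[(F4)] If $(s_i)_{i=1}^l$ is a plegma family in $\ff$, then $|s_1|\leq\ldots\leq|s_l|$, and hence $\max s_1<\ldots<\max s_l$.
\item[(F5)] If $(x_s)_{s\in\ff}$ is bounded, then $(x_s)_{s\in\ff\res M'}$ generates a spreading model for some $M'\in[M]^\infty$.
\end{enumerate}
By (F3), $\ff\res M$ contains plegma families of any length which start arbitrarily late, provided that $o(\ff)\geq1$.

\section{Weighted trees}
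Here we define the functions from which the norm is assembled and prove the inequalities that hold for all trees. Until the end of Section \ref{smodels} we fix $p$ and $\xi$ as in Theorem \ref{main}. For $j\in\nn$ we put
\[
\ee_j=2^{-j}\min\{1,p-1\},\qquad \rho_j=\frac1{1+\ee_j},\qquad n_j=2^{4^j}.
\]
Then $\rho_j$ increases to $1$, $\rho_1>1/2$ and $p\rho_1>1$. Moreover,
\begin{equation}\label{param}
\sum_j\ee_j\leq1,\qquad\sum_jj\ee_j\leq2,\qquad n_j^{\ee_j}\to\infty.
\end{equation}

\subsection{Definition and basic properties}
\begin{defn}
Weighted trees $T$, their sets of leaves $\Lambda(T)\subseteq\nn$ and their values $T(v)$ at $v\in c_{00}^+$ are defined recursively.
\begin{enumerate}
\item[(i)] Each $\lambda\in\nn$ is a tree. It has no weights, its only leaf is $\lambda$, and its value at $v$ is $v(\lambda)$.
\item[(ii)] Let $j\in\nn$, $d\geq2$, and let $T_1,\ldots,T_d$ be trees with pairwise disjoint sets of leaves, all of whose weights exceed $j$. Then $T=[j;T_1,\ldots,T_d]$ is a tree whose root has weight $j$ and children $T_1,\ldots,T_d$. We set $\Lambda(T)=\bigcup_i\Lambda(T_i)$ and
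\[
T(v)=\Big(\sum_{i=1}^dT_i(v)^{\rho_j}\Big)^{1/\rho_j}.
\]
\end{enumerate}
\end{defn}

A \emph{node} is a vertex which is not a leaf, and we identify it with the subtree rooted at it. For $\lambda\in\Lambda(T)$, the \emph{branch} $b_T(\lambda)$ is the set of weights of the nodes on the path from the root to $\lambda$.

If $E\subseteq\nn$ meets $\Lambda(T)$, the \emph{restriction} $T|E$ is obtained by deleting every vertex whose subtree has no leaf in $E$, and then replacing each node which is left with one child by that child. We have $(T|E)(v)=T(E(v))$ and $b_{T|E}(\lambda)\subseteq b_T(\lambda)$.

\begin{lem}\label{convex}
Let $T$ be a tree and let $0<\rho\leq1$ satisfy $\rho\leq\rho_j$ for every weight $j$ of $T$. Then $w\mapsto T(|w|^{1/\rho})^\rho$ is a lattice norm on $\rr^{\Lambda(T)}$, and $T(v)\leq\|v\|_\rho$ for $v\in c_{00}^+$.
\end{lem}
\begin{proof}
At a node of weight $j$ this function is the $\ell^{\rho_j/\rho}$-sum of the corresponding functions of the children. So it is a lattice norm by induction. The unit vectors have norm one, and the triangle inequality gives the second assertion.
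\end{proof}

\begin{lem}\label{mass}
If $T(v)>0$, there is a probability measure $\mu$ on $\Lambda(T)$ such that
\[
T(E(v))\geq\big(1-2\mu(\Lambda(T)\setminus E)\big)T(v)\quad\text{for all }E\subseteq\Lambda(T).
\]
\end{lem}
\begin{proof}
Use the norm of Lemma \ref{convex} with $\rho=\rho_1$. Let $f\geq0$ be a norm one functional which norms $w=v^{\rho_1}$, and put $\mu(E)=f(E(w))/f(w)$. Then $T(E(v))\geq\mu(E)^{1/\rho_1}T(v)$, and $\mu(E)^{1/\rho_1}\geq\mu(E)^2\geq2\mu(E)-1$.
\end{proof}

\begin{lem}\label{collapse}
Let $T$ be a tree and let $y_1,\ldots,y_N\in c_{00}^+$ be disjointly supported, with $T(y_q)>0$ for all $q$. There are leaves $\lambda_q\in\supp y_q$ such that
\[
T\Big(\sum_qy_q\Big)\leq T\Big(\sum_qT(y_q)e_{\lambda_q}\Big).
\]
\end{lem}
\begin{proof}
This is clear if $T$ is a leaf. Let $T=[j;T_1,\ldots,T_d]$, $\rho=\rho_j$, and let $P$ be the set of pairs $(q,i)$ with $T_i(y_q)>0$. Apply the inductive hypothesis to each $T_i$ and the vectors $y_q$ with $(q,i)\in P$. This gives leaves $\lambda_{qi}\in\Lambda(T_i)\cap\supp y_q$. For $z\in[0,\infty)^P$ put
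\[
g(z)=\sum_{i=1}^dT_i\Big(\sum_{q:(q,i)\in P}z_{qi}^{1/\rho}e_{\lambda_{qi}}\Big)^\rho.
\]
Then $T(\sum_qy_q)^\rho\leq g(z^0)$, where $z^0_{qi}=T_i(y_q)^\rho$. The point $z^0$ lies in the product of simplices given by $\sum_iz_{qi}=T(y_q)^\rho$, $1\leq q\leq N$. By Lemma \ref{convex} the function $g$ is convex, so its maximum on this product is attained at a vertex. A vertex selects one index $i(q)$ for each $q$, and the value of $g$ there is $T(\sum_qT(y_q)e_{\lambda_{q\,i(q)}})^\rho$.
\end{proof}

\subsection{Substitution and pruning}
For a nonempty family $\aaa$ of trees and $v\in c_{00}^+$ we set
\[
\Phi_\aaa(v)=\sup\Big\{\sum_\nu T_\nu(y_\nu):\ T_\nu\in\aaa,\ y_\nu\in c_{00}^+,\ \sum_\nu y_\nu\leq v\Big\},
\]
where the sums are finite. The function $\Phi_\aaa$ is monotone, positively homogeneous and superadditive, that is, $\Phi_\aaa(v+w)\geq\Phi_\aaa(v)+\Phi_\aaa(w)$. We shall repeatedly use the following immediate consequence of the definition.
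\begin{enumerate}
\item[(M)] If $\Psi\geq0$ is superadditive and $T\leq\Psi$ for all $T\in\aaa$, then $\Phi_\aaa\leq\Psi$.
\end{enumerate}
The same is true on the cone of vectors supported in a given set. Since $\|\cdot\|_\rho$ is superadditive on $c_{00}^+$ for $\rho\leq1$, Lemma \ref{convex} gives $\Phi_\aaa(v)\leq\|v\|_{\rho_1}<\infty$.

\begin{lem}\label{subst}
Let $S$ be a tree and let $E_q$, $q\in\Lambda(S)$, be pairwise disjoint subsets of $\nn$ with union $E$. Let $\aaa_q$ be a nonempty family of trees with leaves in $E_q$. Suppose that, whenever each leaf $q$ of $S$ is replaced by a member of $\aaa_q$, the result is a tree belonging to $\aaa$. Then
\[
S\Big(\sum_q\Phi_{\aaa_q}(v)e_q\Big)\leq\Phi_\aaa(E(v))\quad\text{for all }v\in c_{00}^+.
\]
\end{lem}
\begin{proof}
For each $q$ take finitely many $T_{q\nu}\in\aaa_q$ and $y_{q\nu}\in c_{00}^+$ with $\sum_\nu y_{q\nu}\leq E_q(v)$, and let $a_q=\sum_\nu T_{q\nu}(y_{q\nu})$. If $a_q>0$, discard the zero terms and put $\pi_{q\nu}=T_{q\nu}(y_{q\nu})/a_q$. If $a_q=0$, keep one term and put $\pi_{q\nu}=1$. In either case $\sum_\nu\pi_{q\nu}=1$ and $T_{q\nu}(y_{q\nu}/\pi_{q\nu})=a_q$.

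For a choice of indices $\theta=(\nu_q)_q$, let $T_\theta\in\aaa$ be obtained by replacing each leaf $q$ of $S$ by $T_{q\nu_q}$, and put
\[
\pi_\theta=\prod_q\pi_{q\nu_q},\qquad y_\theta=\pi_\theta\sum_q\frac{y_{q\nu_q}}{\pi_{q\nu_q}}.
\]
Then $\sum_\theta y_\theta=\sum_{q,\nu}y_{q\nu}\leq E(v)$ and $T_\theta(y_\theta)=\pi_\theta S(\sum_qa_qe_q)$. Summing over $\theta$ we get $S(\sum_qa_qe_q)\leq\Phi_\aaa(E(v))$. Now let $a_q$ tend to $\Phi_{\aaa_q}(v)$.
\end{proof}

Suppose that the children of every node of $T$ have been partitioned into nonempty groups. Choose one group at each node, and let $E$ be the set of leaves which can be reached from the root by moving only to children in the chosen groups. We call $T|E$ a \emph{pruning} of $T$. A node at which a singleton is chosen does not appear in the pruning.

\begin{lem}\label{prune}
Let $(c_j)_j$ be positive integers with $\prod_jc_j^{\ee_j}<\infty$. Suppose that the children of each node of $T$ of weight $j$ are partitioned into at most $c_j$ groups, and let $\aaa$ be the family of all prunings of $T$. Then $T\leq\big(\prod_jc_j^{\ee_j}\big)\Phi_\aaa$.
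\end{lem}
\begin{proof}
For a leaf we have $T=\Phi_\aaa$. Put $C_j=\prod_{i\geq j}c_i^{\ee_i}$. We show by induction that $T\leq C_j\Phi_\aaa$ when $T=[j;T_1,\ldots,T_d]$. For a group $I$ at the root let $E_I=\bigcup_{i\in I}\Lambda(T_i)$, and let $\aaa_i$ be the family of prunings of $T_i$. By H\"older's inequality, the inductive hypothesis and Lemma \ref{subst},
\[
\begin{split}
T(v)&\leq c_j^{\ee_j}\sum_I\Big(\sum_{i\in I}T_i(v)^{\rho_j}\Big)^{1/\rho_j}
\leq C_j\sum_I\Big(\sum_{i\in I}\Phi_{\aaa_i}(v)^{\rho_j}\Big)^{1/\rho_j}\\
&\leq C_j\sum_I\Phi_\aaa(E_I(v))\leq C_j\Phi_\aaa(v).
\end{split}
\]
The last step uses that the sets $E_I$ are disjoint.
\end{proof}

\section{The space $X$}
We now select the trees which enter the norm, and estimate sums of disjointly supported vectors from both sides.

\subsection{The definition of the space $X$}
Fix a regular family $\g$ of order $\xi$. A reader interested only in finite orders may take the Schreier family $\{s:|s|\leq\min s\}\cup\{\emptyset\}$.

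\begin{defn}\label{adm}
Let $h\in\nn$. A node $[j;T_1,\ldots,T_d]$ has overlap at most $h$ if the following holds. For every choice of leaves $\lambda_i\in\Lambda(T_i)$, $1\leq i\leq d$, there is a union $G$ of at most $hn_j$ members of $\g$ such that each finite interval disjoint from $G$ meets $b_{T_i}(\lambda_i)$ for at most $h$ indices $i$.

A tree is admissible if each of its nodes $[j;T_1,\ldots,T_d]$ has overlap at most $h$ for some $h\in\nn$, depending on the node, with $2^hd\leq n_j$. It is almost admissible if the same holds with $2^hd\leq2n_j$.
\end{defn}

In an admissible tree we have $d\leq n_j$ and $h\leq4^j$ at each node of weight $j$. A node which survives in a restriction has no more children than before, and its overlap is still at most $h$. Hence restrictions of admissible trees are admissible. Admissibility does not depend on the labels of the leaves.

For $A\subseteq\nn$ we denote by $\Phi_A$ the function associated to the family of admissible trees with all weights in $A$. This family contains all leaves. We write $\Phi=\Phi_\nn$, and for $x\in c_{00}$ we set
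\[
\|x\|_A=\Phi_A(|x|^p)^{1/p},\qquad\|x\|=\Phi(|x|^p)^{1/p}.
\]

\begin{prop}\label{norm}
For every $A\subseteq\nn$, $\|\cdot\|_A$ is a $1$-symmetric lattice norm on $c_{00}$ with $\|e_n\|_A=1$. It is $p\rho_1$-convex and $p$-concave with constants one.
\end{prop}
\begin{proof}
We have $\|v\|_1\leq\Phi_A(v)\leq\|v\|_{\rho_1}$, and $\Phi_A$ is invariant under permutations. The function $w\mapsto\Phi_A(|w|^{1/\rho_1})^{\rho_1}$ is the supremum of the functions
\[
w\mapsto\Big(\sum_\nu T_\nu\big(g_\nu|w|^{1/\rho_1}\big)\Big)^{\rho_1},
\]
over admissible $T_\nu$ with weights in $A$ and sequences $g_\nu\geq0$ with $\sum_\nu g_\nu\leq1$. By Lemma \ref{convex}, each of these is an $\ell^{1/\rho_1}$-sum of lattice seminorms. So the supremum is a lattice norm, and $\|\cdot\|_A$ is its $p\rho_1$-convexification. The $p$-concavity is the superadditivity of $\Phi_A$.
\end{proof}

The space $X$ is the completion of $(c_{00},\|\cdot\|)$. A Banach lattice which is $r$-convex for some $r>1$ and $r'$-concave for some $r'<\infty$, both with constant one, is uniformly convex \cite[Theorem 1.f.1]{LT}. Thus $X$ is uniformly convex, and in particular reflexive. The norms $\|\cdot\|_A\leq\|\cdot\|$ extend to $X$ by continuity. They increase with $A$, and since trees are finite,
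\begin{equation}\label{finite}
\|x\|_A=\sup_K\|x\|_{A\cap[1,K]}\quad\text{for all }x\in X.
\end{equation}

\begin{lem}\label{trim}
The following hold.
\begin{enumerate}
\item[(i)] Every almost admissible tree $T$ satisfies $T\leq2\Phi$.
\item[(ii)] For $A\subseteq\nn$ and $K\in\nn$ we have $\|x\|_A\leq D_K\|x\|_{A\setminus[1,K]}$, where $D_K=\prod_{j\leq K}n_j^{\ee_j/p}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) At a node with parameters $j,d,h$ we have $2\leq d\leq2n_j2^{-h}$. Hence $n_j2^{-h}$ is a positive integer, and the children can be divided into at most two groups of size at most $n_j2^{-h}$. All prunings are then admissible, and Lemma \ref{prune} applies with $\prod_j2^{\ee_j}\leq2$.

(ii) Let $T$ be admissible with weights in $A$. Divide the children into singletons at the nodes of weight at most $K$, and use a single group at the other nodes. Lemma \ref{prune} gives $T\leq D_K^p\Phi_{A\setminus[1,K]}$, and we conclude by (M).
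\end{proof}

\subsection{The upper estimate}
\begin{prop}\label{upper}
For disjointly supported $x_1,\ldots,x_N\in c_{00}$ we have
\[
\Big\|\sum_qx_q\Big\|\leq\Big\|\sum_q\|x_q\|e_q\Big\|.
\]
\end{prop}
\begin{proof}
Let $E_q=\supp x_q$. For $v\geq0$ supported in $\bigcup_qE_q$ put
$\Psi(v)=\Phi\big(\sum_q\Phi(E_q(v))e_q\big)$. This function is superadditive. Let $T$ be admissible. Applying Lemma \ref{collapse} to those $E_q(v)$ on which $T$ does not vanish, and using the symmetry of $\Phi$, we obtain
\[
T(v)\leq\Phi\Big(\sum_qT(E_q(v))e_q\Big)\leq\Psi(v).
\]
By (M), $\Phi(v)\leq\Psi(v)$. Take $v=\sum_q|x_q|^p$.
\end{proof}

\begin{cor}\label{notlp}
The space $X$ satisfies an upper $\ell^r$-estimate for disjointly supported vectors, for every $1\leq r<p$. Its basis is not equivalent to the usual basis of any $\ell^r$.
\end{cor}
\begin{proof}
Given $r<p$, choose $K$ with $p\rho_{K+1}\geq r$. By Lemma \ref{convex} and (M), $\Phi_{(K,\infty)}\leq\|\cdot\|_{\rho_{K+1}}$. Lemma \ref{trim}(ii) then gives $\|x\|\leq D_K\|x\|_r$, and the first assertion follows from Proposition \ref{upper}. It also shows that the basis could be equivalent to that of $\ell^r$ only if $r\geq p$.

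On the other hand, let $d=n_j/2$. The tree $[j;1,\ldots,d]$ is admissible with $h=1$, because the branches of its children are empty. Hence $\|e_1+\ldots+e_d\|\geq d^{1/p}(n_j/2)^{\ee_j/p}$, and the last factor tends to infinity by (\ref{param}). This excludes $r\geq p$.
\end{proof}

\subsection{The lower estimate}
For a finite set $A\subseteq\nn$ let $\partial A=\{n\in A:n+1\notin A\}$.

\begin{prop}\label{lower}
Let $A_1,\ldots,A_N$ be pairwise disjoint finite sets with $\partial A_q\in\g$ for all $q$. For disjointly supported $x_1,\ldots,x_N\in c_{00}$ we have
\[
\Big\|\sum_q\|x_q\|_{A_q}e_q\Big\|\leq8\Big\|\sum_qx_q\Big\|.
\]
\end{prop}
\begin{proof}
We may assume that no $x_q$ is zero. Put $v_q=|x_q|^p/\|x_q\|_{A_q}^p$, so that $\Phi_{A_q}(v_q)=1$. For $y\geq0$ supported in $[1,N]$ define the superadditive function
\[
\Psi(y)=\Phi\Big(\sum_qy(q)v_q\Big).
\]
It suffices to prove $\Phi(y)\leq8\Psi(y)$ and then take $y(q)=\|x_q\|_{A_q}^p$. By (M), and since we may restrict trees, it is enough to show that $S\leq8\Psi$ for every admissible $S$ with leaves in $[1,N]$.

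Let $\mathcal B$ be the family of admissible trees $S$ with leaves in $[1,N]$ such that $b_S(q)<A_q$ for every leaf $q$.

\textbf{Step 1.} Every admissible $S$ with leaves in $[1,N]$ satisfies $S\leq4\Phi_{\mathcal B}$.

Consider a node of $S$ of weight $j$. Call a child \emph{special} if it has a leaf $q$ with $A_q\cap[1,j]\neq\emptyset$. The sets $A_q$ are disjoint, so at most $j$ children are special. Let each special child form a group by itself, and let the remaining children form one group. If the node appears in a pruning, the latter group was chosen, so every leaf $q$ below the node satisfies $\{j\}<A_q$. Thus all prunings belong to $\mathcal B$. Lemma \ref{prune} completes the step, since $\prod_j(j+1)^{\ee_j}\leq\prod_j2^{j\ee_j}\leq4$.

\textbf{Step 2.} Every $S\in\mathcal B$ satisfies $S\leq2\Psi$.

Let $\aaa_q$ be the family of admissible trees with weights in $A_q$ and leaves in $\supp v_q$. Replace each leaf $q$ of $S$ by some $T_q\in\aaa_q$. As $S\in\mathcal B$, the weights still increase along the branches, so we obtain a tree $T$. We check that $T$ is almost admissible. Only the nodes coming from $S$ need to be examined.

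Let $[j;S_1,\ldots,S_d]$ be a node of $S$ with overlap at most $h$, where $2^hd\leq n_j$. Choose a leaf in each child of the corresponding node of $T$. The resulting branches have the form $b_{S_i}(q_i)\cup\beta_i$, where $q_i\in\Lambda(S_i)$ and $\beta_i\subseteq A_{q_i}$. Let $G$ be given by Definition \ref{adm} for the leaves $q_1,\ldots,q_d$ of $S$, and put
\[
G'=G\cup\partial A_{q_1}\cup\ldots\cup\partial A_{q_d}.
\]
This is a union of at most $hn_j+d\leq(h+1)n_j$ members of $\g$. Let $U$ be a finite interval disjoint from $G'$. It meets $b_{S_i}(q_i)$ for at most $h$ indices. If $U$ meets $A_{q_i}$, then $\max U\in A_{q_i}$, because $U\cap\partial A_{q_i}=\emptyset$. By disjointness this happens for at most one index. So the node of $T$ has overlap at most $h+1$, and $2^{h+1}d\leq2n_j$.

For $v=\sum_qy(q)v_q$ we have $\Phi_{\aaa_q}(v)=y(q)$. Lemma \ref{subst}, Lemma \ref{trim}(i) and (M) now give $S(y)\leq2\Phi(v)=2\Psi(y)$.

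By Step 2 and (M) we have $\Phi_{\mathcal B}\leq2\Psi$, and Step 1 finishes the proof.
\end{proof}

\section{Gaps in the weights}
To apply Proposition \ref{lower} to an arbitrary sequence, we must norm its terms by trees with disjoint sets of weights. The next proposition makes this possible. Its point is that $K$ does not depend on $L$.

\begin{prop}\label{gap}
Let $(x_\gamma)_{\gamma\in\Gamma}$ be a bounded family in $X$, $\vv$ an ultrafilter on $\Gamma$ and $A\subseteq\nn$. Suppose that $\lim_\vv\|x_\gamma\|_A>c>0$. Then for every sufficiently large $K$,
\[
\lim_\vv\|x_\gamma\|_{A\setminus(K,L]}>c\quad\text{for all }L\geq K.
\]
\end{prop}
\begin{proof}
By monotonicity it suffices to find one such $K$. Choose $\sigma$ and $\eta>0$ with
\[
\frac{1-4\eta}{1+\eta}\,\sigma>c^p\quad\text{and}\quad0<\sigma<\lim_\vv\|x_\gamma\|_A^p.
\]
We may assume that $\|x_\gamma\|_A^p>\sigma$ for all $\gamma$. For each $\gamma$ take finitely many admissible trees $T_\nu$ with weights in $A$, and vectors $y_\nu\in c_{00}^+$, such that
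\[
\sum_\nu y_\nu\leq|x_\gamma|^p,\qquad T_\nu(y_\nu)>0,\qquad\sum_\nu T_\nu(y_\nu)=\sigma.
\]
Let $\mu_\nu$ be given by Lemma \ref{mass} for $T_\nu$ and $y_\nu$. Select $\nu$ with probability $T_\nu(y_\nu)/\sigma$, and then a leaf $\lambda$ according to $\mu_\nu$. Let $P_\gamma$ be the distribution of the branch $b_{T_\nu}(\lambda)$. It is a probability measure on the compact space $2^\nn$. Let $P$ be the weak$^*$ limit of the measures $P_\gamma$ along $\vv$.

By (\ref{param}) and countable additivity there is $K$ such that
\begin{equation}\label{chooseK}
\prod_{j>K}4^{j\ee_j}<1+\eta\quad\text{and}\quad P\{b:b\text{ is finite and }b\not\subseteq[1,K]\}<\eta.
\end{equation}
Again by countable additivity, there are finite intervals $U_1<U_2<\ldots$ with
\begin{equation}\label{chooseU}
P\{b:b\text{ is infinite and }b\cap U_i=\emptyset\}<2^{-i}\eta\quad\text{for all }i.
\end{equation}

Now fix $L\geq K$. The sets $[1,L]\cup G$, where $G$ is a union of at most $4^Ln_L$ members of $\g$, form a compact family of finite sets. None of them meets every $U_i$. By compactness there is $m$ such that none of them meets all of $U_1,\ldots,U_m$. The set
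\[
Z=\{b\subseteq\nn:\ b\cap(K,L]\neq\emptyset,\text{ and }b\cap U_i=\emptyset\text{ for some }i\leq m\}
\]
is clopen, and $P(Z)<2\eta$ by (\ref{chooseK}) and (\ref{chooseU}). Therefore $P_\gamma(Z)<2\eta$ for $\vv$-almost every $\gamma$.

Fix such a $\gamma$, and let $E_\nu$ be the set of leaves $\lambda$ of $T_\nu$ with $b_{T_\nu}(\lambda)\notin Z$. By Lemma \ref{mass},
\begin{equation}\label{kept}
\sum_\nu T_\nu(E_\nu(y_\nu))\geq(1-2P_\gamma(Z))\sigma\geq(1-4\eta)\sigma.
\end{equation}

We claim that a node of $T_\nu$ of weight $j\in(K,L]$ has at most $4^j$ children with a leaf in $E_\nu$. Indeed, choose a leaf in each child, taking it from $E_\nu$ whenever possible. Let $h\leq4^j$ and $G$ be given by admissibility for this choice. Some $U_i$ with $i\leq m$ is disjoint from $[1,L]\cup G$. If a chosen leaf $\lambda$ lies in $E_\nu$, then $b_{T_\nu}(\lambda)$ contains $j$ and is not in $Z$, so it meets $U_i$. All elements of $U_i$ exceed $j$. Hence $U_i$ meets the branch of $\lambda$ within the child containing $\lambda$. This can happen for at most $h$ children, which proves the claim.

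If $E_\nu\neq\emptyset$, apply Lemma \ref{prune} to $T_\nu|E_\nu$, using singletons at the nodes with weight in $(K,L]$ and a single group at all other nodes. The prunings are admissible and have their weights in $A\setminus(K,L]$. By the claim and (\ref{chooseK}),
\[
T_\nu(E_\nu(y_\nu))\leq(1+\eta)\Phi_{A\setminus(K,L]}(y_\nu).
\]
This also holds if $E_\nu=\emptyset$. Summing over $\nu$ and using (\ref{kept}), we get
\[
\|x_\gamma\|^p_{A\setminus(K,L]}\geq\frac{1-4\eta}{1+\eta}\,\sigma
\]
for $\vv$-almost every $\gamma$, as required.
\end{proof}

\section{The spreading models of $X$}\label{smodels}
We first describe all bounded families in $X$ indexed by a regular thin family of order at most $\xi$. Theorem \ref{main} is then deduced from this description.

\subsection{The structure of bounded $\ff$-sequences}
\begin{thm}\label{structure}
Let $\ff$ be regular thin with $1\leq o(\ff)\leq\xi$, let $M_0\in[\nn]^\infty$, and let $(x_s)_{s\in\ff\res M_0}$ be bounded in $X$. There are $M\in[M_0]^\infty$ and $x_0\in X$ such that one of the following holds.
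\begin{enumerate}
\item[(1)] $\|x_s-x_0\|\to0$ as $\min s\to\infty$, $s\in\ff\res M$.
\item[(2)] There is $C$ such that, for every sequence $(s_q)_q$ of pairwise disjoint members of $\ff\res M$, the sequence $(x_{s_q}-x_0)_q$ is $C$-equivalent to $(e_q)_q$ and spans a complemented subspace of $X$.
\end{enumerate}
\end{thm}
\begin{proof}
Fix a free ultrafilter $\uu$ on $M_0$. For $t\in\hf\res M_0$ define an ultrafilter $\uu_t$ on $\ff\res M_0$ by well founded recursion. If $t\in\ff$, it is the principal ultrafilter at $t$. Otherwise it is determined by
\[
\lim_{\uu_t}f=\lim_{n\to\uu}\ \lim_{\uu_{t\cup\{n\}}}f\quad\text{for all bounded }f:\ff\res M_0\to\rr.
\]
Let $x_t$ be the weak limit of $(x_s)_s$ along $\uu_t$, which exists by reflexivity. For $t\notin\ff$ it is the weak limit of $(x_{t\cup\{n\}})_n$ along $\uu$. Put $x_0=x_\emptyset$. After subtracting $x_0$ we may assume that $x_\emptyset=0$. For $A\subseteq\nn$ let
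\[
\psi_t(A)=\lim_{s\to\uu_t}\|x_s\|_A.
\]

Suppose first that $\psi_\emptyset(\nn)=0$. Choose $m_1<m_2<\ldots$ in $M_0$ so that $t\cup\{m_i\}\in\hf$ and $|\psi_{t\cup\{m_i\}}(\nn)-\psi_t(\nn)|<2^{-i}$ for all $t\in\hf\setminus\ff$ contained in $\{m_1,\ldots,m_{i-1}\}$. With $M=\{m_i:i\in\nn\}$ we get $\|x_s\|\leq\sum_{m_i\in s}2^{-i}$ for $s\in\ff\res M$, and (1) holds.

From now on let $c=\psi_\emptyset(\nn)/2>0$, and let $H$ be given by (F2).

\textbf{Step 1.} We construct $m_1<m_2<\ldots$ in $M_0$ and integers $K_0<K_1<\ldots$ with $K_i\geq H(m_i)$. For $t\in\hf$ contained in $\{m_i:i\in\nn\}$, define $l(t)$ by $\max t=m_{l(t)}$, with $l(\emptyset)=0$. Put
\[
I_i=(K_{i-1},K_i],\qquad B_t=\bigcup_{m_i\in t}I_i,\qquad A_t=[1,K_0]\cup B_t\cup(K_{l(t)},\infty).
\]
The following will hold for every such $t$.
\begin{enumerate}
\item[(a)] If $t\notin\ff$, then $\psi_t\big(A_t\setminus(K_{l(t)},L]\big)>c$ for all $L\geq K_{l(t)}$.
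\item[(b)] If $t\in\ff$, then $\|x_t\|_{[1,K_0]\cup B_t}>c$.
\item[(c)] If $t\neq\emptyset$, then $\|(\nn\setminus I_{l(t)})(x_t-x_{t^-})\|<2^{-l(t)}$.
\end{enumerate}

Since $A_\emptyset=\nn$, Proposition \ref{gap} provides $K_0$ such that (a) holds for $t=\emptyset$. Suppose that $m_1,\ldots,m_{i-1}$ and $K_0,\ldots,K_{i-1}$ have been chosen. For each $t\in\hf\setminus\ff$ contained in $\{m_1,\ldots,m_{i-1}\}$ put $A_t'=A_t\setminus(K_{l(t)},K_{i-1}]$. By (a), $\psi_t(A'_t)>c$. Hence for $\uu$-almost every $n$ we have $t\cup\{n\}\in\hf$,
\[
\psi_{t\cup\{n\}}(A_t')>c\quad\text{and}\quad\big\|[1,K_{i-1}](x_{t\cup\{n\}}-x_t)\big\|<2^{-i-1}.
\]
Let $m_i$ be such an $n$, common to the finitely many sets $t$ and larger than the terms already chosen. Whatever the value of $K_i$, we have $A_{t\cup\{m_i\}}=A_t'$. For all sufficiently large $K_i$ the sets $t\cup\{m_i\}$ therefore satisfy (a) by Proposition \ref{gap}, (b) by (\ref{finite}), and (c) because $(e_n)_n$ is a basis. We choose such a $K_i$ larger than $K_{i-1}$ and $H(m_i)$.

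\textbf{Step 2.} Let $\kappa=c/(2D_{K_0})$ and $R=\sup_s\|x_s\|$. Choose $i_0$ with $2^{-i_0}\leq\kappa/2$, and put $M=\{m_i:i>i_0\}$. We verify (2).

Let $(s_q)_q$ be pairwise disjoint members of $\ff\res M$. The finite sets $B_{s_q}$ are pairwise disjoint. Also $\partial B_{s_q}\subseteq\{K_i:m_i\in s_q\}$, and the latter set is in $\g$, since $H(s_q)\in\g$ and $\g$ is spreading. So $\partial B_{s_q}\in\g$.

Put $z_q=B_{s_q}(x_{s_q})$. Since $x_s=\sum_{\emptyset\neq t\sqsubseteq s}(x_t-x_{t^-})$, property (c) gives
\begin{equation}\label{pert}
\sum_q\|x_{s_q}-z_q\|\leq\sum_q\sum_{m_i\in s_q}2^{-i}\leq\kappa/2.
\end{equation}
By (b) and Lemma \ref{trim}(ii), $\|x_{s_q}\|_{B_{s_q}}\geq2\kappa$, and hence $\|z_q\|_{B_{s_q}}\geq\kappa$. Propositions \ref{upper} and \ref{lower} yield, for all $a\in c_{00}$,
\[
\frac\kappa8\Big\|\sum_qa_qe_q\Big\|\leq\Big\|\sum_qa_qz_q\Big\|\leq R\Big\|\sum_qa_qe_q\Big\|.
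\]
By the Hahn--Banach theorem there are functionals $f_q$ with $f_q(z_q)=1$ and $|f_q(x)|\leq\kappa^{-1}\|B_{s_q}(x)\|_{B_{s_q}}$ for $x\in X$. They are biorthogonal to $(z_q)_q$. By Proposition \ref{lower}, $\|\sum_qf_q(x)e_q\|\leq8\kappa^{-1}\|x\|$ for $x\in c_{00}$. Thus $x\mapsto\sum_qf_q(x)z_q$ defines a bounded projection onto the closed span of $(z_q)_q$.

Finally, by (\ref{pert}) the operator $Vx=\sum_qf_q(x)(x_{s_q}-z_q)$ has norm at most $1/2$. So $\mathrm{Id}+V$ is an automorphism of $X$, it and its inverse have norm at most $2$, and it maps $z_q$ to $x_{s_q}$. This proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We have seen that $X$ is uniformly convex with a normalized $1$-symmetric basis. Part (iv) follows from Proposition \ref{norm} and Corollary \ref{notlp}.

In both alternatives of Theorem \ref{structure}, $x_s$ tends weakly to $x_0$ as $\min s\to\infty$ in $\ff\res M$. In case (2) this is because $(e_n)_n$ is weakly null, and every sequence of finite sets whose minima tend to infinity has a pairwise disjoint subsequence.

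(ii) Apply Theorem \ref{structure} with $\ff=[\nn]^1$. For a normalized weakly null sequence we must have $x_0=0$. So (1) is impossible, and (2) holds.

(i) Reflexivity excludes $\ell^1$ and $c_0$. If $X$ contained $\ell^r$ with $1<r<\infty$, then by (ii) its basis would be equivalent to that of $\ell^r$, contrary to Corollary \ref{notlp}.

(iii) Let $(x_s)_{s\in\ff\res M_0}$ generate a non trivial spreading model $(\widetilde e_n)_n$, where $o(\ff)\leq\xi$. Take $M$ and $x_0$ from Theorem \ref{structure}. Alternative (1) would make the model trivial, so (2) holds. Fix $a_1,\ldots,a_l\in\rr$. For a plegma family $(s_i)_{i=1}^l$ in $\ff\res M$ write
\[
\sum_ia_ix_{s_i}=\Big(\sum_ia_i\Big)x_0+w,\qquad w=\sum_ia_i(x_{s_i}-x_0).
\]
By (2), $\|w\|$ is within a factor $C$ of $\|\sum_ia_ie_i\|$. As $\min s_1\to\infty$ the vector $w$ tends weakly to zero, so $|\sum_ia_i|\,\|x_0\|\leq\|\sum_ia_i\widetilde e_i\|$. The triangle inequality then gives $\limsup\|w\|\leq2\|\sum_ia_i\widetilde e_i\|$. Consequently
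\[
\max\Big\{\Big|\sum_ia_i\Big|\|x_0\|,\ \frac1{2C}\Big\|\sum_ia_ie_i\Big\|\Big\}\leq\Big\|\sum_ia_i\widetilde e_i\Big\|\leq\Big|\sum_ia_i\Big|\|x_0\|+C\Big\|\sum_ia_ie_i\Big\|.
\]
If $x_0=0$, the model is equivalent to $(e_n)_n$. If $x_0\neq0$, it is equivalent to $(e_1+e_{n+1})_n$. The latter sequence converges weakly to $e_1$. Therefore it is not Schauder basic and its closed span is $X$.

Every non trivial classical spreading model of a space isomorphic to $X$ is equivalent to one of $X$: transfer the generating sequence to $X$ and pass to a subsequence. The assertion on $k$-iterated spreading models now follows by induction on $k$. \qed

\begin{rem}
For normalized weakly null sequences, the only constant in the proof which depends on the sequence is $D_{K_0}$. Some such dependence is unavoidable, by the positive results of \cite{AOST,FPR} for uniformly bounded constants.
\end{rem}

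\section{Uniqueness for all countable orders}
This section contains the proof of Theorem \ref{sharp}. Throughout it, $Y$ and $(e_n)_n$ are as in that theorem and $\|\cdot\|$ is the norm of $Y$. If $Y$ is $p$-concave, its basis dominates that of $\ell^p$, so only the first assertion needs proof. Put
\[
\Gamma(N)=\max\Big\{\Big\|\sum_{i=1}^Na_ie_i\Big\|:\ \|a\|_p=1\Big\}.
\]
We assume that $\Gamma(N)\to\infty$ and derive a contradiction.

\subsection{A well founded tree}
Let $\Delta(n)$ be the least constant such that
\[
\Big\|\sum_{i=1}^ny_i\Big\|\leq\Delta(n)\Big(\sum_{i=1}^n\|y_i\|^p\Big)^{1/p}
\]
for all successive $y_1,\ldots,y_n\in c_{00}$, where zero vectors are allowed. By hypothesis, $\Delta(n)=O(n^\ee)$ for every $\ee>0$. Hence for each $N$ there is $n$ with $\Delta(nN)\leq2\Delta(n)$; otherwise $\Delta(N^k)\geq2^k$ for all $k$. Fix such an $n$, and let $W_N$ be the set of sums of $n$ successive vectors $y_i\in c_{00}$ with $\Delta(n)(\sum_i\|y_i\|^p)^{1/p}\leq1$.

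The set $W_N$ is solid, invariant under right shifts, and contained in the unit ball. It contains a vector $u_N$ with $\|u_N\|\geq1/2$. By the choice of $n$, any successive $x_1,\ldots,x_N\in W_N$ satisfy $\|\sum_ia_ix_i\|\leq2\|a\|_p$.

A \emph{$(k,N)$-set} is a set of the form $W_{N_1}+\ldots+W_{N_k}$ with all $N_i\geq N$. There are countably many such sets. In a decomposition of an element of a $(k,N)$-set, the summands may be restricted to the support of that element. Therefore
\begin{equation}\label{test}
\Big\|\sum_{i=1}^Na_ix_i\Big\|\leq2k\|a\|_p\quad\text{for successive }x_1,\ldots,x_N\text{ in a given }(k,N)\text{-set}.
\end{equation}

Let $\mathcal T$ be the countable tree of finite sequences $(Q_1,\ldots,Q_l)$ with the following two properties. Each $Q_i$ is a $(k,N)$-set for some $k,N$ with $\Gamma(N)\geq ik$, and $Q_1\cap\ldots\cap Q_l$ contains a unit vector.

\begin{lem}\label{wf}
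The tree $\mathcal T$ is well founded.
\end{lem}
\begin{proof}
Suppose that $(Q_i)_i$ is an infinite branch. By shift invariance there is a normalized block sequence with $x_l\in Q_1\cap\ldots\cap Q_l$. A subsequence generates a Schauder basic spreading model $(\widetilde e_n)_n$. By (\ref{test}), for every $i$ there is $a\neq0$ with
$\|\sum_na_n\widetilde e_n\|\leq\frac2i\|\sum_na_ne_n\|$. Thus $(\widetilde e_n)_n$ is not equivalent to $(e_n)_n$, contrary to the hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
The next lemma will show that no countable ordinal bounds the rank of $\mathcal T$.

\begin{lem}\label{system}
Let $\ff$ be regular thin. There are positive integers $k_t$, for $t\in\hf\setminus\ff$, and $(k_{t^-},\max t)$-sets $Q_t$, for $\emptyset\neq t\in\hf$, with the following property. For every $s\in\ff$, some finitely supported unit vector belongs to all $Q_t$ with $\emptyset\neq t\sqsubseteq s$.
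\end{lem}
\begin{proof}
We use induction on $o(\ff)$. The case $\ff=\{\emptyset\}$ is trivial. Otherwise, for each $n$ with $\{n\}\in\hf$, the family $\{s:\{n\}<s,\ \{n\}\cup s\in\ff\}$ is regular thin of smaller order. Apply the inductive hypothesis to all these families. We obtain integers $k'_t$ for nonempty $t\in\hf\setminus\ff$, and $(k'_{t^-},\max t)$-sets $Q'_t$ for $t\in\hf$ with $|t|\geq2$. We also obtain finitely supported unit vectors $x_s$, $s\in\ff$, with $x_s\in Q'_t$ whenever $t\sqsubseteq s$ and $|t|\geq2$. After shifting, we may assume that $s<\supp x_s$.

Choose $M$ satisfying the conclusions of (F3) and (F5), and so sparse that, for $s\in\ff\res M$, the support of $x_s$ ends before the next element of $M$ after $\max s$. By (F4), plegma families in $\ff\res M$ index successive vectors. So the spreading model is Schauder basic, and hence equivalent to $(e_n)_n$. Thus there is $C\in\nn$ such that, for every $m$ and every plegma family $(s_i)_{i=1}^m$ in $\ff\res M$ which starts late enough,
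\begin{equation}\label{equiv}
C^{-1}\Big\|\sum_{i=1}^ma_ie_i\Big\|\leq\Big\|\sum_{i=1}^ma_ix_{s_i}\Big\|\leq C\Big\|\sum_{i=1}^ma_ie_i\Big\|\quad\text{for all }a\in\rr^m.
\end{equation}
Put $k_\emptyset=2C^2$.

Fix $n$ with $\{n\}\in\hf$. Choose $m$ with $\supp u_n\subseteq[1,m]$, and a tail $M_n$ of $M$ on which (\ref{equiv}) holds for this $m$. For $t\subseteq\nn$ and $1\leq i\leq m$ write
\[
t^i=\{M_n(ml+i):l\in t\}.
\]
Since $\hf$ is spreading, $t\in\hf$ implies $t^i\in\hf$, and $t\in\hf\setminus\ff$ implies $t^i\in\hf\setminus\ff$. Let $Q_{\{n\}}$ be the sum of $2C^2$ copies of $W_n$. For $t\in\hf$ with $\min t=n$, put $k_t=2C\sum_{i=1}^mk'_{t^i}$ if $t\notin\ff$. If $|t|\geq2$, let $Q_t$ be the sum of $2C$ copies of $Q'_{t^1}+\ldots+Q'_{t^m}$. As $\max t^i\geq\max t$, every $Q_t$ is a $(k_{t^-},\max t)$-set.

Now let $s\in\ff$ with $\min s=n$. Let $s_i$ be the initial segment of the infinite set $(s\cup(\max s,\infty))^i$ which belongs to $\ff$. Then $s^i\sqsubseteq s_i$, and $(s_i)_{i=1}^m$ is a plegma family in $\ff\res M_n$. Put $z=\sum_{i=1}^mu_n(i)x_{s_i}$. By (\ref{equiv}), $\|z\|\geq1/(2C)$. Applying (\ref{equiv}) to the successive vectors which witness $u_n\in W_n$, we get $z\in CW_n$. Since $|u_n(i)|\leq1$, we also have $z\in Q'_{t^1}+\ldots+Q'_{t^m}$ for every $t\sqsubseteq s$ with $|t|\geq2$. Hence $z/\|z\|$ belongs to $Q_t$ for all nonempty $t\sqsubseteq s$.
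\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The tree $\mathcal T$ is countable and, by Lemma \ref{wf}, well founded. So its rank is a countable ordinal $\alpha$. By (F1) there is a regular thin family $\ff$ with $o(\ff)>\alpha$. Let $k_t$ and $Q_t$ be given by Lemma \ref{system}. Since $\Gamma(N)\to\infty$, we can choose $M$ so sparse that $\Gamma(\max t)\geq|t|\,k_{t^-}$ for every nonempty $t\in\hf\res M$. Send $t\in\hf\res M$ to the sequence of the sets $Q_u$, $\emptyset\neq u\sqsubseteq t$, listed by increasing length of $u$. This is a strictly monotone map from $\hf\res M$ into $\mathcal T$. By (F1) it follows that $o(\ff)\leq\alpha$, a contradiction. Hence $\Gamma$ is bounded, that is, $(e_n)_n$ is dominated by the usual basis of $\ell^p$.
\end{proof}

\begin{rem}
The upper block estimates in Theorem \ref{sharp} were used only to control the growth of $\Delta$. We do not know whether, without any such assumption, a reflexive space whose Schauder basic spreading models of all countable orders are mutually equivalent must have some $\ell^p$ or $c_0$ as its spreading model.
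\end{rem}

\begin{thebibliography}{CDKM}

\bibitem[A]{A} Z. Altshuler, \emph{A Banach space with a symmetric basis which contains no $\ell_p$ or $c_0$, and all of its symmetric basic sequences are equivalent}, Compositio Math. 35 (1977), 189--195.

\bibitem[AOST]{AOST} G. Androulakis, E. Odell, Th. Schlumprecht and N. Tomczak-Jaegermann, \emph{On the structure of the spreading models of a Banach space}, Canad. J. Math. 57 (2005), 673--707.

\bibitem[AS]{AS} G. Androulakis and Th. Schlumprecht, \emph{The Banach space $S$ is complementably minimal and subsequentially prime}, Studia Math. 156 (2003), 227--242.

\bibitem[AKT1]{AKT1} S. A. Argyros, V. Kanellopoulos and K. Tyros, \emph{Finite order spreading models}, Adv. Math. 234 (2013), 574--617; section numbers refer to arXiv:1105.2732.

\bibitem[AKT2]{AKT2} S. A. Argyros, V. Kanellopoulos and K. Tyros, \emph{Higher order spreading models}, Fund. Math. 221 (2013), 23--68.

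\bibitem[AM]{AM} S. A. Argyros and P. Motakis, \emph{On the complete separation of asymptotic structures in Banach spaces}, Adv. Math. 362 (2020); arXiv:1902.10092.

\bibitem[B]{B} J. Bourgain, \emph{On separable Banach spaces, universal for all separable reflexive spaces}, Proc. Amer. Math. Soc. 79 (1980), 241--246.

\bibitem[BS]{BS} A. Brunel and L. Sucheston, \emph{On $B$-convex Banach spaces}, Math. Systems Theory 7 (1974), 294--299.

\bibitem[CDKM]{CDKM} P. G. Casazza, S. J. Dilworth, D. Kutzarova and P. Motakis, \emph{On uniqueness and plentitude of subsymmetric sequences}, Israel J. Math. (2022).

\bibitem[CKKM]{CKKM} P. G. Casazza, N. J. Kalton, D. Kutzarova and M. Masty{\l}o, \emph{Complex interpolation and complementably minimal spaces}, Lecture Notes in Pure and Appl. Math. 175, Dekker, 1996, 135--143.

\bibitem[DKSS]{DKSS} S. J. Dilworth, D. Kutzarova, B. Sar{\i} and S. Stankov, \emph{Duals of Tirilman spaces have unique subsymmetric basic sequences}, arXiv:2210.15744.

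\bibitem[DOS]{DOS} S. J. Dilworth, E. Odell and B. Sari, \emph{Lattice structures and spreading models}, Israel J. Math. 161 (2007), 387--411.

\bibitem[DLT]{DLT} P. Dodos, J. Lopez-Abad and S. Todorcevic, \emph{Banach spaces and Ramsey theory: some open problems}, arXiv:1006.2668.

\bibitem[FPR]{FPR} V. Ferenczi, A. M. Pelczar and C. Rosendal, \emph{On a question of Haskell P. Rosenthal concerning a characterization of $c_0$ and $\ell_p$}, Bull. London Math. Soc. 36 (2004), 396--406.

\bibitem[FJ]{FJ} T. Figiel and W. B. Johnson, \emph{A uniformly convex Banach space which contains no $\ell_p$}, Compositio Math. 29 (1974), 179--190.

\bibitem[J]{J} R. C. James, \emph{Uniformly non-square Banach spaces}, Ann. of Math. 80 (1964), 542--550.

\bibitem[Kr]{Kr} J. L. Krivine, \emph{Sous-espaces de dimension finie des espaces de Banach r\'eticul\'es}, Ann. of Math. 104 (1976), 1--29.

\bibitem[LT]{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces II}, Springer, 1979.

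\bibitem[OS]{OS} E. Odell and Th. Schlumprecht, \emph{On the richness of the set of $p$'s in Krivine's theorem}, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995, 177--198.

\bibitem[Z]{Z} M. Zippin, \emph{On perfectly homogeneous bases in Banach spaces}, Israel J. Math. 4 (1966), 265--272.

\end{thebibliography}

\end{document}
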